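# The zero–one law for order-invariant first-order logic and for constant-depth circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that order-invariant first-order logic obeys the zero–one law on $G(n,p)$, both for constant $p$ and for $p=n^{-\alpha}$ with $\alpha$ irrational. Every order-invariant formula is, on almost all of these graphs, equivalent to a first-order formula that does not use the order. The proof rests on a new circuit lower bound: polynomial-size constant-depth circuits cannot distinguish two isomorphic random graphs from two independent ones. It also follows that every graph property has covariance at most $n^{-1+o(1)}$ with every such circuit on $G(n,1/2)$. This exponent is optimal.

## 1. Introduction

First-order sentences obey the zero–one law on $G(n,p)$ for constant $p$ [7, 11], and for $p=n^{-\alpha}$ with $\alpha$ irrational [22]. If a sentence may also use a linear order of the vertices, its probability need not converge [5]. What survives is Shelah's *very weak zero–one law* [21]: the probabilities at $n$ and $n+1$ differ by $o(1)$. Boppana and Spencer [3] determined how far apart the two sizes may be taken.

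Shelah asked for the model theory behind this law [21, Discussion 4.2(5)]: "in some sense first order formulas cannot express too much, but can we find a more direct statement fulfilling this?" We give such a statement. A formula with order can say complicated things about $n$ and about the ordering, but it can say nothing new about the underlying random graph.

### Results

Throughout, **$\alpha$ is either $0$ or a positive irrational**, and $p=p(n)\in(0,1)$ satisfies
$$p=n^{-\alpha+o(1)},\qquad 1-p=n^{-o(1)}.\tag{1}$$
Constant $p$ falls under $\alpha=0$. We write $G$ for $G(n,p)$.

A first-order formula $\varphi(\bar y)$ using adjacency and $<$ is *order-invariant* if, for every finite graph and every tuple of vertices, its truth value does not depend on the linear order chosen.

**Theorem 1 (zero–one law and collapse).** The probability of every order-invariant sentence tends to $0$ or $1$, and the limit depends on $p$ only through $\alpha$. Moreover, for every order-invariant formula $\varphi(\bar y)$ there is a first-order formula $\psi(\bar y)$ without $<$, depending only on $\varphi$ and $\alpha$, such that
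$$\Pr\big[G\models\forall\bar y\,(\varphi\leftrightarrow\psi)\big]\to1 .$$
If $\alpha=0$, then $\psi$ can be taken quantifier-free.

An *$\mathrm{AC}^0$ circuit* has unbounded fan-in AND, OR and NOT gates, size at most $n^c$ and depth at most $d$, where $c$ and $d$ are fixed. We assume neither uniformity nor symmetry. For a function $f$ of a graph on $[n]$, let $\bar f(G)$ be the average of $f$ over all relabellings of $G$.

**Theorem 2 (symmetrized circuits are almost constant).** Let $f$ be an $\mathrm{AC}^0$ circuit.

1. $\operatorname{Var}\bar f(G)\le n^{-\Omega(1)}$. If $\alpha=0$, then $\operatorname{Var}\bar f(G)\le n^{-2+o(1)}$.
2. For every $A$ there is a $K$ such that, for large $n$, the function $\bar f$ is within $n^{-A}$ in $L^2$ of an isomorphism-invariant polynomial of degree less than $K$.

**Theorem 3 (random graph isomorphism).** Let $f$ be an $\mathrm{AC}^0$ circuit on pairs of graphs. Let $G'$ be an independent copy of $G$, and let $\pi$ be a uniformly random permutation. Then
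$$|\mathbb E f(G,\pi G)-\mathbb E f(G,G')|\le n^{-\Omega(1)}.$$
If $\alpha=0$, the bound is $n^{-2+o(1)}$.

We prove all three theorems also for random structures in any finite relational signature, where each atomic fact holds independently with probability $p$. In that generality $n^{-2+o(1)}$ becomes $n^{-1+o(1)}$.

Theorem 2 has three immediate consequences.

* **Arbitrary sentences with order.** Suppose a sentence, invariant or not, has probability $a_n$ on the random ordered graph. Then for almost every individual graph, the fraction of its orderings that satisfy the sentence is $a_n+o(1)$.
* **Every graph property is hard on average.** For any graph property $P$ we have $\operatorname{Cov}(f,P)=\operatorname{Cov}(\bar f,P)$. So no $\mathrm{AC}^0$ circuit predicts $P$ better than the best constant guess by more than $n^{-\Omega(1)}$, or by more than $n^{-1+o(1)}$ when $\alpha=0$.
* **Thresholds are rational.** Suppose a graph property in $\mathrm{AC}^0$ has probability bounded away from $0$ and $1$ in $G(n,q_n)$, where $q_n\le1/2$. Then every limit point of $\log(1/q_n)/\log n$ is a positive rational.

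### Sharpness

For rational $\alpha\in(0,1]$ there is a strictly balanced graph $H$ with $v(H)/e(H)=\alpha$ [20]. The probability that $G(n,n^{-\alpha})$ contains $H$ tends to a limit in $(0,1)$, so all three theorems fail for such $\alpha$.

At $p=1/2$, the exponent $2$ is attained by a single edge variable in Theorem 2, and by the conjunction of one edge from each graph in Theorem 3. The covariance between an edge and the majority of all edges is $\Theta(1/n)$.

Polynomial size cannot be replaced by $n^{O(\log n)}$, because that size suffices to detect cliques of the critical order. We do not determine where between these sizes the theorems stop holding.

### Previous work

Order-invariant first-order logic is strictly stronger than first-order logic (Gurevich; see [16, Theorem 5.3]). It is local [12], but locality gives no information on rigid graphs of bounded diameter such as $G(n,1/2)$. Collapse to first-order logic was known on tame classes, such as trees [1] and graphs of bounded tree-depth [6]. See [10] for a current account.

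For circuits, the best general results come from influences and thresholds. Graph properties of constant variance on $G(n,1/2)$ have total influence at least $(\log n)^{2-o(1)}$ [4, 14]. The optimal threshold width $O(1/\log^2 n)$ for monotone properties is obtained in the recent preprint [18]. Polynomial-size circuits of depth $d$ have total influence $O(\log^{d-1}n)$ [2]. Together these bounds show that graph properties of depth $2$ are almost constant on $G(n,1/2)$. This comparison cannot reach depth $3$, since the critical clique property has total influence $O(\log^2n)$.

Gamarnik, Mossel and Zadik [9] exclude from $\mathrm{AC}^0$ the properties whose threshold window is narrower than every inverse polylogarithm. Friedgut [8] shows that coarse thresholds occur only at rational exponents. Neither result covers windows of inverse polylogarithmic width. Theorem 2 needs no hypothesis on the window. To our knowledge, Theorems 1–3 are new already for $p=1/2$.

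### Method

We interpolate between independent and isomorphic pairs of graphs. Along the way we count the sets of edges on which a tuple of gates depends and which are matched by the hidden isomorphism. Passing through a gate of small polynomial fan-in halves the exponent in our bound on this count. A differential inequality then restores the full exponent, by expressing small matched sets through larger ones (Section 4).

For irrational $\alpha$, the starting point of the interpolation needs a separate estimate (Section 3). A reader interested only in $\alpha=0$ can skip that section.

Two ideas come from Rossman [19] (see also [15]): tracking the edges of a planted pattern on which a gate depends, and splitting a gate into partial gates. The function $\delta$ and the closed sets used below come from Shelah and Spencer [22]. The proofs use two outside results, Håstad's switching lemma and the circuit form of Shelah's very weak law.

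## 2. Preliminaries

**Edges and roots.** An *edge* is a potential atomic fact: an unordered pair in the case of graphs, and a relation symbol with a tuple of vertices in general. Let $a$ bound the number of vertices in an edge.

Fix $r\ge0$ and call $1,\dots,r$ the *roots*. Theorems 2 and 3 need only $r=0$. Let $X$ be the set of edges on $[n]$ that contain a non-root vertex, and let $\Gamma$ be the group of permutations of $[n]$ that fix every root. Let $X'$ be a copy of $X$ on a disjoint copy of $[n]$, and put $Y=X\cup X'$. The group $\Gamma\times\Gamma$ acts on $Y$. We regard functions of the variables in $X$ also as functions of the variables in $Y$.

For $J\subseteq Y$, let $V(J)$ be the set of non-root vertices of $J$. Put
$$v(J)=|V(J)|,\qquad \delta(J)=v(J)-\alpha|J|,\qquad \operatorname{def}(J)=\max_{I\subseteq J}\,(-\delta(I))\ge0 .$$
Sets $J$ of a given bounded size form $O(1)$ orbits, and the orbit of $J$ has $\Theta(n^{v(J)})$ members.

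**Circuits.** Fix an integer $c\ge1$. Let $\mathcal C_0$ consist of the literals and the constants. Let $\mathcal C_d$ consist of the ANDs and ORs of at most $n^c$ members of $\mathcal C_{d-1}$. These classes increase with $d$ and are closed under negation and restriction. Every $\mathrm{AC}^0$ circuit computes a function in one of them.

**Asymptotics.** We write $U\lesssim W$ if, for every $\varepsilon>0$, we have $U\le n^{\varepsilon}W$ for all large $n$. The number of roots, the lengths of tuples and the sizes of edge sets are held fixed as $n\to\infty$. All estimates are uniform over the choice of circuits and edge sets, and over the correlation parameter $\rho$ introduced later.

**Relevant edges.** Let $F$ be a tuple of Boolean functions on $\{0,1\}^Y$. For $z\in\{0,1\}^Y$ and $T\subseteq Y$, fix the variables outside $T$ as in $z$. Let $\operatorname{Rel}_F(z,T)\subseteq T$ be the set of variables on which at least one of the restricted functions depends. Directly from the definition:

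* **(R1)** If $\operatorname{Rel}_F(z,T)=Q$, then $\operatorname{Rel}_F(z,Q)=Q$.
* **(R2)** If $T\subseteq T^+$ and $z^*$ agrees with $z$ outside $T^+$, then $\operatorname{Rel}_F(z^*,T)\subseteq\operatorname{Rel}_F(z,T^+)$.

In Sections 2 and 3, the coordinates of $z$ are independent Bernoulli($p$) variables, and $\sigma$ is an independent uniform element of $\Gamma\times\Gamma$. Define
$$q_F(J)=\Pr[\operatorname{Rel}_F(z,\sigma J)=\sigma J].$$
By (R1), for every $Z\subseteq J$,
$$\Pr[\operatorname{Rel}_F(z,\sigma J)=\sigma Z]\le q_F(Z).\tag{2}$$

We use the following standard consequence of Håstad's switching lemma [13; 17, §4.4].

**Fact A.** For all $c,d,A$ and $\varepsilon>0$ there is a $b$ such that the following holds for large $n$ and every $f\in\mathcal C_d$. Independently leave each variable free with probability $n^{-\varepsilon}$, and otherwise set it to a uniform bit. Then with probability at least $1-n^{-A}$, the restriction of $f$ depends on at most $b$ variables.

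Indeed, if variables are left free with probability $\lambda$, a DNF or CNF of width $w$ has decision-tree depth at least $s$ after the restriction with probability at most $(5\lambda w)^s$. Apply this in $d$ rounds, with $\lambda=n^{-\varepsilon/d}$ and large constant $s$, and take a union bound over the gates.

**Lemma 4.** For every tuple $F$ from $\mathcal C_d$ and every $J\subseteq Y$,
$$q_F(J)\lesssim n^{-\delta(J)-\operatorname{def}(J)}.$$

*Proof.* We first show that, for every fixed $k$,
$$\sum_{|T|=k}\Pr[\operatorname{Rel}_F(z,T)=T]\lesssim n^{\alpha k}.\tag{3}$$
Put $p_0=\min(p,1-p)=n^{-\alpha+o(1)}$. Generate $z$ as follows. Each coordinate is *live* with probability $2p_0$. Live coordinates receive uniform bits, and the others receive the likelier value. Independently, star each live coordinate with probability $n^{-\varepsilon}$.

Fix all unstarred coordinates as in $z$, and let $R$ be the number of variables on which the restricted tuple depends. We always have $R\le|Y|=O(n^a)$. So Fact A with $A=ak$, applied conditionally on the live set, gives $\mathbb E R^k=O(1)$.

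The event $\operatorname{Rel}_F(z,T)=T$ depends only on coordinates outside $T$. It is therefore independent of the event that all of $T$ is starred. When both events occur, $T$ lies among the $R$ relevant variables. Hence the left side of (3) is at most $(2p_0n^{-\varepsilon})^{-k}\,\mathbb E R^k$. As $\varepsilon$ is arbitrary, (3) follows.

Now fix $I\subseteq J$ and condition on the values of $\sigma$ on $V(I)$. Let $F^*$ be the tuple of all restrictions of members of $F$ by assignments to $\sigma I$. Put $T=\sigma(J\setminus I)$. If $\operatorname{Rel}_F(z,\sigma J)=\sigma J$, then $\operatorname{Rel}_{F^*}(z,T)=T$. Each possible value of $T$ has conditional probability $O(n^{-v(J)+v(I)})$. Applying (3) to $F^*$ gives $q_F(J)\lesssim n^{-\delta(J)+\delta(I)}$. Choose $I$ to minimize $\delta(I)$. ∎

## 3. Large patterns at irrational exponents

In this section $\alpha$ is irrational. Lemma 4 gives little for a large pattern $J$ with $\delta(J)$ and $\operatorname{def}(J)$ both near $0$. We prove a bound whose exponent improves linearly with $|J|$.

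**Lemma 5.** For every integer $\ell\ge1$ there is $\kappa=\kappa(a,\alpha,\ell)>0$ with the following property. Let $Q,R_1,R_2,\ldots\subseteq Y$ be finitely many sets with $|R_j\setminus Q|\le\ell$, and put $M=|\bigcup_jR_j\setminus Q|$. Then there is a set $I$ of at most $M$ indices such that
$$\Big|\delta\Big(Q\cup\bigcup_{j\in I}R_j\Big)\Big|\ge\kappa M.$$

*Proof.* Put $\varepsilon=\min\{|i-\alpha j|:0\le i\le a\ell,\ 1\le j\le\ell\}>0$.

Starting from $Q$, we add sets $R_j$ one at a time. Call $R_j$ *active* if it is not contained in the current set. Adding it changes $\delta$ by its *increment*, which is the number of its missing non-root vertices minus $\alpha$ times the number of its missing edges. The increment of an active set has absolute value at least $\varepsilon$.

We proceed in alternating phases, which may be empty. In a positive phase, we add active sets of positive increment for as long as one exists. In a negative phase, we do the same with negative increments.

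Suppose $R_j$ is active at the ends of two consecutive phases. Then its increment has changed sign, so its total number of missing vertices and edges has dropped. That number is initially at most $(a+1)\ell$. Hence after $h=(a+1)\ell+1$ phases no set is active.

The total number of steps lies between $M/\ell$ and $M$. Some phase therefore changes $\delta$ by at least $\varepsilon M/(\ell h)$. At its beginning or at its end we have $|\delta|\ge\varepsilon M/(2\ell h)$. ∎

**Proposition 6.** There is $\gamma_d>0$, depending only on $a,\alpha,c,d$, such that for every tuple $F$ from $\mathcal C_d$ and every $J\subseteq Y$,
$$q_F(J)\lesssim n^{\operatorname{def}(J)-\gamma_d|J|}.$$

Note that $\gamma_d$ does not depend on $r$, on $|J|$ or on the length of $F$.

*Proof.* We use induction on $d$. For $d=0$ we have $q_F(J)=O(n^{-v(J)})$ and $-v(J)\le\operatorname{def}(J)-\alpha|J|$. So we may take $\gamma_0=\alpha$.

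Let $d\ge1$ and write $\gamma=\gamma_{d-1}$. Define, in this order,
$$\ell=\lceil2c/\gamma\rceil,\quad \kappa=\kappa(a,\alpha,\ell),\quad \eta=\kappa/4,\quad w=\lfloor c/\eta\rfloor+1,\quad \beta=\frac{\kappa}{4w},$$
$$\theta=\min\Big(\frac1{2w},\frac{\beta}{a+\alpha}\Big),\qquad \gamma_d=\tfrac12\min(\gamma\theta,\beta).$$
We may assume
$$\operatorname{def}(J)<\beta|J|,\tag{4}$$
since otherwise the claimed bound is at least $1$.

Write $F=(f_1,\dots,f_t)$. After negating some members, each $f_i$ is the OR of at most $n^c$ *children* in $\mathcal C_{d-1}$. Given $(z,\sigma)$, we restrict every function by fixing the variables outside $\sigma J$ as in $z$, and we identify $\sigma J$ with $J$. For a function or tuple $H$, let $\operatorname{rel}(H)\subseteq J$ be the set of variables on which its restriction depends. We must bound $\Pr[\operatorname{rel}(F)=J]$.

**Step 1: outside a small set, every child depends on few edges.** Start with $B=\emptyset$. While some child $g$ has $|\operatorname{rel}(g)\setminus B|>\ell$, add $\operatorname{rel}(g)$ to $B$. At the end,
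$$|\operatorname{rel}(g)\setminus B|\le\ell\quad\text{for every child }g,\tag{5}$$
and $B=\operatorname{rel}(H)$ for a tuple $H$ of at most $|B|/\ell$ children.

Fix $B_0\subseteq J$. A union bound over such tuples, together with (2) and the induction hypothesis, gives
$$\Pr[B=B_0]\lesssim n^{c|B_0|/\ell}\,n^{\operatorname{def}(B_0)-\gamma|B_0|}\le n^{\operatorname{def}(J)-\gamma|B_0|/2}.$$
Thus $\Pr[|B|>\theta|J|]\lesssim n^{\operatorname{def}(J)-\gamma_d|J|}$. It remains to show that the event
$$\mathcal E=\{\operatorname{rel}(F)=J,\ |B|\le\theta|J|\}$$
has probability $\lesssim n^{-\beta|J|/2}$. In Steps 2 and 3 we fix $(z,\sigma)\in\mathcal E$.

**Step 2: some partial ORs depend on a set with large $\delta$.** For each $i$, divide the children of $f_i$ into classes according to their restrictions. There are $N\le t\,2^{2^{|J|}}=O(1)$ classes in all. List them so that their sizes satisfy
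$$n^c\ge m_1\ge\dots\ge m_N\ge1.$$
Say that class $j$ belongs to $f_{i_j}$ and has restriction $\xi_j$. For $0\le u\le N$ put
$$\Phi_{i,u}=\bigvee_{j\le u,\ i_j=i}\xi_j,\qquad Q_u=\bigcup_{i}\ \bigcup_{j\le u}\operatorname{rel}(\Phi_{i,j}).$$
Then $\emptyset=Q_0\subseteq\dots\subseteq Q_N=J$, because $\Phi_{i,N}$ is the restriction of $f_i$.

The value of $\lfloor\eta^{-1}\log_nm_j\rfloor$ splits the list into at most $w$ intervals. For one of these intervals, say $(u,u']$, we have
$$|Q_{u'}\setminus Q_u|\ge|J|/w,\qquad m_j\ge n^{-\eta}m_{u+1}\quad(u<j\le u').\tag{6}$$
For $u<j\le u'$, put
$$\Xi_j=\Phi_{i_j,u}\vee\xi_j,\qquad R_j=\operatorname{rel}(\Xi_j).$$
Since $R_j\subseteq Q_u\cup\operatorname{rel}(\xi_j)$, (5) gives $|R_j\setminus(Q_u\cup B)|\le\ell$.

The sets $R_j$ cover $Q_{u'}\setminus Q_u$. To see this, let $e\in Q_j\setminus Q_{j-1}$ with $u<j\le u'$. Then $\Phi_{i_j,j}$ depends on $e$, and $\Phi_{i_j,j-1}$ does not. Since $\Phi_{i_j,j}=\Phi_{i_j,j-1}\vee\Xi_j$, the function $\Xi_j$ depends on $e$. Consequently
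$$M:=\Big|\bigcup_jR_j\setminus(Q_u\cup B)\Big|\ge\frac{|J|}{w}-\theta|J|\ge\frac{|J|}{2w}.$$

Apply Lemma 5 with $Q=Q_u\cup B$. We obtain a set $I$ of at most $M$ indices such that $Z=Q_u\cup\bigcup_{j\in I}R_j$ satisfies $|\delta(Z\cup B)|\ge\kappa M$. Also
$$|\delta(Z\cup B)-\delta(Z)|\le(a+\alpha)|B|\le\beta|J|\le\kappa M/2 .$$
So $|\delta(Z)|\ge\kappa M/2\ge\beta|J|$. By (4), $\delta(Z)$ must be positive. Therefore
$$\delta(Z)\ge2\eta M\ge\beta|J|.\tag{7}$$

**Step 3: these partial ORs can be sampled without knowing $(z,\sigma)$.** Define a random function $h\in\mathcal C_d$ as follows. Choose $i\in[t]$ and $s\in\{1,\dots,\lceil c\log_2n\rceil+1\}$ uniformly. Keep each child of $f_i$ independently with probability $2^{-s}$, and let $h$ be the OR of the kept children. The law of $h$ does not depend on $(z,\sigma)$.

Put $m_{N+1}=1$. Given $0\le b\le N$, consider the value of $s$ with $2m_{b+1}\le2^s<4m_{b+1}$. For this $s$, the classes of $f_i$ behave independently, and:

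* each class $j\le b$ has a kept member with probability at least $1-e^{-1/4}$;
* each class $j>b$ has no kept member with probability at least $1/2$;
* if $b=u$, each class $j\in(u,u']$ has a kept member with probability at least $n^{-\eta}/8$, by (6).

There are $O(1)$ classes. Hence the restriction of $h$ equals any prescribed $\Phi_{i,b}$ with probability $\Omega(1/\log n)$, and equals any prescribed $\Xi_j$ with probability $\Omega(n^{-\eta}/\log n)$.

The set $Z$ is the joint relevant set of the functions $\Xi_j$ with $j\in I$, together with at most $|J|$ functions $\Phi_{i,b}$ with $b\le u$. Pad this list to length $2|J|$ with the constant function $\Phi_{1,0}=0$. Let $H$ be a tuple of $2|J|$ independent copies of $h$. By (7),
$$\Pr_H[\operatorname{rel}(H)=Z]\gtrsim n^{-\eta M}\ge n^{-\delta(Z)/2}.$$

**Step 4: conclusion.** We have shown that, uniformly in $(z,\sigma)$,
$$\mathbf 1_{\mathcal E}\lesssim\sum_{Z\subseteq J:\ \delta(Z)\ge\beta|J|}n^{\delta(Z)/2}\,\Pr_H[\operatorname{rel}(H)=Z].$$
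Take expectations over $(z,\sigma)$. For each fixed $H$, (2) and Lemma 4 give $\Pr_{z,\sigma}[\operatorname{rel}(H)=Z]\lesssim n^{-\delta(Z)}$. Hence $\Pr[\mathcal E]\lesssim n^{-\beta|J|/2}$. ∎

## 4. Interpolating to a hidden isomorphism

We return to general $\alpha$, zero or irrational.

For $\pi\in\Gamma$ and $0\le\rho\le1$, define a distribution on $z=(x,x')\in\{0,1\}^Y$ as follows. The pairs $(x_e,x'_{\pi e})$, for $e\in X$, are independent. With probability $\rho$, the two entries of a pair equal a single Bernoulli($p$) bit. Otherwise they are independent Bernoulli($p$) bits.

Write $\mathbb E_{\rho,\pi}$ for expectation under this distribution. Write $\mathbb E_\rho$ when $\pi$ is also chosen uniformly. For $S\subseteq X$, put $S^\pi=S\cup(\pi S)'\subseteq Y$.

Let $\partial_e\Phi$ be the value of $\Phi$ with coordinate $e$ set to $1$, minus its value with that coordinate set to $0$. Let $\partial_T=\prod_{e\in T}\partial_e$. For one pair, the $\rho$-derivative of the probability of an outcome is $p(1-p)$ for the outcomes $00$ and $11$, and $-p(1-p)$ for $01$ and $10$. The product rule therefore gives, for every real function $\Phi$,
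$$\frac{d}{d\rho}\,\mathbb E_{\rho,\pi}\Phi=p(1-p)\sum_{e\in X}\mathbb E_{\rho,\pi}\,\partial_e\partial_{(\pi e)'}\Phi.\tag{8}$$

To treat both cases together, we give each edge a set of *marks*. If $\alpha>0$, the only mark of an edge is the edge itself. If $\alpha=0$, its marks are its non-root vertices. Let $\|S\|$ be the number of marks occurring in $S$. Thus $\|S\|=|S|$ if $\alpha>0$, and $\|S\|=v(S)$ if $\alpha=0$. In both cases
$$s_k:=\min_{|S|=k}\|S\|\longrightarrow\infty\quad\text{as }k\to\infty.\tag{9}$$
Here $s_k$ is independent of $n$ once $n$ is large.

Let $D_F(z,T)=1$ if every mark of $T$ is a mark of some edge in $\operatorname{Rel}_F(z,T)$, and let $D_F(z,T)=0$ otherwise. For integers $k,s\ge1$ define
$$W_{k,s}(F,\rho)=p^k\sum_{\substack{S\subseteq X\\|S|=k,\ \|S\|\ge s}}\mathbb E_\rho\,D_F(z,S^\pi).$$
Fix $d$. Put $\gamma=\gamma_d$ if $\alpha>0$, and $\gamma=1$ if $\alpha=0$.

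**Lemma 7 (initial value).** For every tuple $F$ from $\mathcal C_d$, we have $W_{k,s}(F,0)\lesssim n^{-\gamma s}$.

*Proof.* At $\rho=0$, the input $z$ has independent coordinates and is independent of $\pi$. Fix $S$ and put $J=S\cup S'$. If $\tilde S$ is uniform in the orbit of $S$, then $\tilde S^\pi$ has the law of $\sigma J$. So the contribution of this orbit is
$$\lesssim n^{\delta(S)}\Pr[D_F(z,\sigma J)=1].$$

If $\alpha>0$, the probability here is $q_F(J)$. The geometric mean of the bounds in Lemma 4 and Proposition 6 is
$$n^{-\delta(J)/2-\gamma|J|/2}=n^{-\delta(S)-\gamma\|S\|}.$$

If $\alpha=0$, then by (2) the probability is at most the sum of $q_F(Z)$ over all $Z\subseteq J$ with $V(Z)=V(J)$. By Lemma 4 this is $\lesssim n^{-2v(S)}=n^{-\delta(S)-\|S\|}$.

In both cases the orbit contributes $\lesssim n^{-\gamma\|S\|}$. There are $O(1)$ orbits. ∎

**Lemma 8 (differential inequality).** For every tuple $F$ of Boolean functions,
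$$\frac{d}{d\rho}W_{k,s}(F,\rho)\le2(k+1)\,W_{k+1,s}(F,\rho).$$

*Proof.* Fix $\pi$ and $S$, and apply (8) to $\Phi=D_F(\cdot,S^\pi)$. This function ignores the coordinates in $S^\pi$, so the terms with $e\in S$ vanish.

Let $e\notin S$, and put $T^+=(S\cup\{e\})^\pi$. Suppose that $\partial_e\partial_{(\pi e)'}\Phi(z)\ne0$. Then, with the other coordinates fixed as in $z$, the function $\Phi$ depends on both $e$ and $(\pi e)'$. But $\Phi$ is determined by the restriction of $F$ to the variables $S^\pi$. So that restriction depends on both coordinates, and both belong to $\operatorname{Rel}_F(z,T^+)$.

Furthermore, $\Phi=1$ for some setting of these two coordinates. By (R2), every mark of $S^\pi$ therefore occurs in $\operatorname{Rel}_F(z,T^+)$. Thus $D_F(z,T^+)=1$.

We have shown that $|\partial_e\partial_{(\pi e)'}\Phi(z)|\le2D_F(z,T^+)$ for all $z$. Now sum over $S$ and $e$, and average over $\pi$. Each set of size $k+1$ arises at most $k+1$ times, and each set that arises has at least $s$ marks. ∎

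**Proposition 9.** For every tuple $F$ from $\mathcal C_d$ and all $k,s\ge1$,
$$W^*_{k,s}(F):=\max_{0\le\rho\le1}W_{k,s}(F,\rho)\lesssim n^{-\gamma s}.\tag{10}$$

*Proof.* Put $m=\lceil n^{\gamma/4}\rceil$. Let $\mathcal L_0=\mathcal C_0$. Let $\mathcal L_{j+1}$ consist of those functions in $\mathcal C_d$ that are an AND or an OR of at most $m$ members of $\mathcal L_j$.

A gate of fan-in at most $n^c$ can be replaced by a tree of fan-in $m$ and height $\lceil4c/\gamma\rceil$. Each new gate is an AND or an OR of some inputs of the old gate, so it still lies in $\mathcal C_d$. Hence $\mathcal C_d=\mathcal L_j$ for the constant $j=d\lceil4c/\gamma\rceil$.

We prove by induction on $j$ that (10) holds for tuples from $\mathcal L_j$, **for all tuple lengths and all $k,s$**.

For a tuple of literals and constants, $D_F(z,T)$ does not depend on $z$. Then $W_{k,s}$ does not depend on $\rho$, and Lemma 7 applies.

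Now let $F$ be a tuple from $\mathcal L_{j+1}$. It is a function of a set $\mathcal H$ of $O(m)$ members of $\mathcal L_j$. Suppose $D_F(z,S^\pi)=1$. For each of the $2\|S\|$ marks of $S^\pi$, choose an edge that carries this mark and is relevant to $F$. This edge is also relevant to some member of $\mathcal H$. Therefore
$$D_F(z,S^\pi)\le\sum_{H\in\mathcal H^{2\|S\|}}D_H(z,S^\pi).$$
Group the sets $S$ by the value $u=\|S\|$ and use the induction hypothesis. For all $k,s$ we get
$$W^*_{k,s}(F)\le\sum_{u=s}^{ak}\ \sum_{H\in\mathcal H^{2u}}W^*_{k,u}(H)\lesssim\sum_{u=s}^{ak}m^{2u}n^{-\gamma u}\lesssim n^{-\gamma s/2}.\tag{11}$$

It remains to recover the factor $2$ in the exponent. Given $k$ and $s$, use (9) to choose a constant $K>k$ with $s_K\ge2s$. Then $W_{K,s}=W_{K,2s}$. So (11), applied with parameters $K$ and $2s$, gives
$$W^*_{K,s}(F)\lesssim n^{-\gamma s}.$$
Integrating Lemma 8 gives, for every $i$,
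$$W^*_{i,s}(F)\le W_{i,s}(F,0)+2(i+1)\,W^*_{i+1,s}(F).$$
The members of $F$ lie in $\mathcal C_d$, so Lemma 7 bounds the first term on the right by $\lesssim n^{-\gamma s}$. Applying this inequality for $i=K-1,\dots,k$ proves (10). ∎

## 5. Proofs of Theorems 2 and 3

Let $g\in\mathcal C_d$ be a function on $\{0,1\}^Y$, and put $\Psi(\rho)=\mathbb E_\rho\,g$. Iterating (8) gives
$$\Psi^{(k)}(\rho)=k!\,(p(1-p))^k\sum_{|S|=k}\mathbb E_\rho\,\partial_{S^\pi}g .$$
If $\partial_{S^\pi}g(z)\ne0$, then every edge of $S^\pi$ is relevant. Hence $|\partial_{S^\pi}g(z)|\le4^kD_g(z,S^\pi)$. Proposition 9 with $s=s_k$ now yields
$$\max_{0\le\rho\le1}|\Psi^{(k)}(\rho)|\lesssim n^{-\gamma s_k}\qquad(k\ge1).\tag{12}$$

**Proof of Theorem 3.** Take $r=0$ and $g=f$. The two expectations in the theorem are $\Psi(1)$ and $\Psi(0)$. By (12), they differ by $\lesssim n^{-\gamma s_1}$. We always have $s_1\ge1$. For graphs with $\alpha=0$ we have $\gamma=1$ and $s_1=2$. ∎

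**Proof of Theorem 2.** We allow any $r$, and let $\bar f$ denote the average of $f$ over $\Gamma$. Let $f\in\mathcal C_d$ be a function on $\{0,1\}^X$. Its orthogonal expansion is
$$f=\sum_{S\subseteq X}(\mathbb E\,\partial_Sf)\,\chi_S,\qquad\chi_S=\prod_{e\in S}(x_e-p).\tag{13}$$
Superscripts $=k$, $<K$ and $\ge K$ denote the parts of the corresponding degrees. Averaging over $\Gamma$ is an orthogonal projection that preserves degrees.

Take $g(x,x')=f(x)f(x')\in\mathcal C_{d+1}$, and from now on let $\gamma$ be the constant for $\mathcal C_{d+1}$. Let $y$ be a $\rho$-correlated copy of $x$, so that $\mathbb E[\chi_S(y)\mid x]=\rho^{|S|}\chi_S(x)$. Then
$$\Psi(\rho)=\mathbb E\,f(x)\bar f(y)=\sum_{k\ge0}\rho^k\,\|\bar f^{=k}\|_2^2 .$$
All coefficients are nonnegative. So (12) gives, for every $K\ge1$,
$$\|\bar f^{\ge K}\|_2^2\le\Psi^{(K)}(1)\lesssim n^{-\gamma s_K}.\tag{14}$$
Taking $K=1$ proves part 1. Taking $K$ large and using (9) proves part 2, with the polynomial $\bar f^{<K}$. ∎

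## 6. Proof of Theorem 1

### 6.1 Concentration with polynomially small error

To handle free variables, we need an error probability small enough for a union bound over tuples. Call $x\in\{0,1\}^X$ *$K$-closed* if there is no set $T$ of at most $K$ edges, all present in $x$, with $\delta(T)<0$. If $\alpha=0$, every $x$ is $K$-closed.

**Proposition 10.** For all $c,d,A$ there is a $K$ such that, for large $n$ and every $f\in\mathcal C_d$ on $\{0,1\}^X$,
$$\Pr\big[x\text{ is $K$-closed and }|\bar f(x)-\mathbb Ef|>1/3\big]\le n^{-A}.$$
If $\alpha>0$, then $K$ can be chosen independently of the number $r$ of roots.

*Proof.* Choose $K$ with $\gamma s_K\ge A+1$. If $\alpha>0$, then $s_K=K$ and $\gamma$ is independent of $r$, so $K$ is independent of $r$. By (14),
$$\Pr[|\bar f^{\ge K}|>1/6]\lesssim n^{-A-1}.$$

Let $S$ range over representatives of the $O(1)$ orbits with $1\le|S|<K$. By (13),
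$$\bar f^{<K}-\mathbb Ef=\sum_Sb_SU_S,\qquad U_S=\sum_{\tilde S\in\Gamma S}\chi_{\tilde S},$$
where $b_S$ is the average of $\mathbb E\,\partial_{\tilde S}f$ over the orbit. Lemma 4 gives
$$|b_S|\le2^{|S|}q_f(S)\lesssim n^{-\delta(S)-\operatorname{def}(S)}.\tag{15}$$

Let $\varepsilon>0$ be the minimum of $|\delta(T)|$ over nonempty $T\subseteq X$ with $|T|\le K$. It does not depend on $n$ once $n$ is large. We claim that, for every fixed integer $t\ge1$,
$$\|\mathbf 1_{K\text{-closed}}\;b_SU_S\|_{2t}\lesssim n^{-\varepsilon/2}.\tag{16}$$
Markov's inequality with $t\varepsilon\ge A+1$ then completes the proof.

To prove (16) we use the inequality
$$\delta(T_1\cup T_2)\le\delta(T_1)+\delta(T_2)-\delta(T_1\cap T_2),\tag{17}$$
which holds because $V(T_1\cap T_2)\subseteq V(T_1)\cap V(T_2)$.

*Case $\operatorname{def}(S)=0$.* Expand $\mathbb E\,U_S^{2t}$ as a sum over tuples $(S_1,\dots,S_{2t})$ of copies of $S$. Each term has absolute value at most $p^{|\bigcup S_i|}$. So each of the $O(1)$ orbits of tuples contributes $\lesssim n^{\delta(\bigcup S_i)}$.

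A term vanishes unless every $S_i$ shares an edge with another member of the tuple. In that case the intersection graph of the tuple has at most $t$ components. We can then order the tuple so that at least $t$ of its members share an edge with an earlier member. Every nonempty subset of a copy of $S$ has $\delta\ge\varepsilon$. So (17) gives $\delta(\bigcup S_i)\le2t\delta(S)-t\varepsilon$. Hence $\|U_S\|_{2t}\lesssim n^{\delta(S)-\varepsilon/2}$, and (16) follows from (15).

*Case $\operatorname{def}(S)>0$.* Here $\operatorname{def}(S)\ge\varepsilon$. Let $N_T$ be the number of copies of $T$ present in $x$, with $N_\emptyset=1$. Then
$$|U_S|\le\sum_{\tilde S\in\Gamma S}\ \prod_{e\in\tilde S}(x_e+p)\lesssim\sum_{T\subseteq S}n^{\delta(S)-\delta(T)}N_T .$$
If $\operatorname{def}(T)>0$, then $N_T=0$ on every $K$-closed $x$. If $\operatorname{def}(T)=0$, then by (17) any union of $2t$ copies of $T$ has $\delta\le2t\delta(T)$, so $\|N_T\|_{2t}\lesssim n^{\delta(T)}$. Therefore $\|\mathbf 1_{K\text{-closed}}\,U_S\|_{2t}\lesssim n^{\delta(S)}$, and (16) again follows from (15). ∎

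### 6.2 The zero–one law with parameters

We use the circuit form of the very weak zero–one law.

**Fact B** (Shelah [21, Theorem 3.1]). Fix a depth and a polynomial size bound. For circuits on $2m+1$ inputs within these bounds, the acceptance probabilities on a uniform input of weight $m$ and on a uniform input of weight $m+1$ differ by $o(1)$, uniformly over the circuits.

Fix an order-invariant formula $\varphi(y_1,\dots,y_k)$. Let $\tau$ be a structure on $[r]$, and let $\bar u\in[r]^k$. For $x\in\{0,1\}^X$, let $f_{\tau,\bar u}(x)$ be the truth value of $\varphi(\bar u)$ in the structure on $[n]$ given by $\tau$ and $x$.

Use the natural order of $[n]$ and replace quantifiers by gates. This shows that $f_{\tau,\bar u}\in\mathcal C_d$, with $c=1$ and with $d$ depending only on $\varphi$. Order-invariance makes $f_{\tau,\bar u}$ invariant under $\Gamma$, so it equals its own average. Let $E(n,p)$ denote its expectation at edge probability $p$.

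**Lemma 11.** $E(n,p(n))$ converges to a value $\operatorname{val}(\tau,\bar u)\in\{0,1\}$. For a given $\alpha$, this value is the same for all sequences $p$ satisfying (1).

*Proof.* By (14) with $K=1$,
$$E(n,p(n))\,\big(1-E(n,p(n))\big)\to0\tag{18}$$
for every sequence satisfying (1).

Let $p$ and $p'$ be two such sequences with the same $\alpha$. Suppose that $E(n,p(n))$ and $E(n,p'(n))$ lie on opposite sides of $1/2$ for infinitely many $n$. Since $E(n,\cdot)$ is continuous, some sequence $p''$ between $p$ and $p'$ has $E(n,p''(n))=1/2$ infinitely often. But $p''$ satisfies (1), which contradicts (18). Hence
$$E(n,p(n))-E(n,p'(n))\to0.\tag{19}$$

Next we show, following [21, §2], that
$$E(n+1,q)-E(n,q)\to0\quad\text{uniformly in }q\in(0,1).\tag{20}$$
Put $m=n-r$. Sample a structure with edge probability $q$ on the roots and $2m+1$ further vertices, with $\tau$ on the roots, and fix it. Consider the truth value of $\varphi(\bar u)$ in the substructure induced on the roots and a subset of the further vertices. Relativizing the quantifiers expresses this value by a polynomial-size constant-depth circuit in the $2m+1$ membership bits. Apply Fact B and average over the sampled structure to get (20).

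Combining (20) with (19) for $p'(n)=p(n+1)$, we see that consecutive terms of $E(n,p(n))$ differ by $o(1)$. By (18), the terms approach the set $\{0,1\}$. So the sequence converges to $0$ or to $1$. By (19), the limit depends on $p$ only through $\alpha$. ∎

The case $r=k=0$ is the zero–one law of Theorem 1.

Now apply Proposition 10 with $A=k+1$. For large $n$, the mean of $f_{\tau,\bar u}$ is within $1/3$ of $\operatorname{val}(\tau,\bar u)$. Therefore
$$\Pr\big[x\text{ is $K$-closed and }f_{\tau,\bar u}(x)\ne\operatorname{val}(\tau,\bar u)\big]\le n^{-k-1}.\tag{21}$$

### 6.3 Eliminating the order

**The case $\alpha=0$.** Given a $k$-tuple of vertices, take its distinct entries as the roots. Every $x$ is $K$-closed. By (21) and a union bound over the $n^k$ tuples, with probability $1-o(1)$ the truth value of $\varphi$ at every tuple is the value that $\operatorname{val}$ assigns to its atomic type. Let $\psi$ be the disjunction of the atomic types with value $1$.

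**The case $\alpha>0$.** Here one value of $K$ serves for all $r$ in (21). For a vertex set $B$, let $e(B)$ be the number of edges of $G$ contained in $B$.

* Call $B$ *light* if $|B|-\alpha e(B)\le k$. We use the same word for the structure induced on $B$.
* Call $B$ *closed* if there is no set $T$ of at most $K$ edges of $G$, none of them contained in $B$, that has fewer than $\alpha|T|$ vertices outside $B$. This is $K$-closedness with $B$ as the set of roots.

Put
$$\varepsilon=\min\{|i-\alpha j|:0\le i\le aK,\ 1\le j\le K\},\qquad h=\lceil(k+1)/\varepsilon\rceil,\qquad b=k+haK .$$
We claim that the following two statements hold with probability $1-o(1)$.

**(i)** *Every $k$-tuple lies in a light closed set of size at most $b$.*

Start with the set $B$ of entries of the tuple. While $B$ is not closed, add the vertices of a violating set $T$. Each step adds at most $aK$ vertices and lowers $|B|-\alpha e(B)$ by at least $\varepsilon$. In particular, $B$ stays light.

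If the process ran for $h$ steps, it would produce a set of size at most $b$ with $|B|-\alpha e(B)\le-1$. The expected number of such sets in $G$ is $\lesssim n^{-1}$. This proves (i).

**(ii)** *Let $r\le b$, let $\tau$ be a light structure on $[r]$, and let $\bar u\in[r]^k$. For every induced embedding $\iota$ of $\tau$ into $G$ with closed image, the truth value of $\varphi(\iota\bar u)$ is $\operatorname{val}(\tau,\bar u)$.*

There are $O(1)$ choices of $(r,\tau,\bar u)$. For each choice, (21) bounds the expected number of violating embeddings by
$$n^r\,p^{e(\tau)}\,n^{-k-1}\lesssim n^{-1},$$
since $\tau$ is light. This proves (ii).

Let $\psi(\bar y)$ say that for some $r\le b$, some light $\tau$ on $[r]$ and some $\bar u$ with $\operatorname{val}(\tau,\bar u)=1$, there is an induced embedding $\iota$ of $\tau$ with closed image and $\iota\bar u=\bar y$. Since $b$ and $K$ are constants, $\psi$ is a first-order formula without the order. It depends only on $\varphi$ and $\alpha$. Whenever (i) and (ii) hold, $\psi$ agrees with $\varphi$ on every tuple. This completes the proof of Theorem 1. ∎
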